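# A QUASI-POLYNOMIAL BOUND ON THE CORRELATION LENGTH FOR LEVEL-SET PERCOLATION OF THE GAUSSIAN FREE FIELD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the excursion sets of the Gaussian free field on $\mathbb Z^d$, $d\ge3$, at a level at distance $\varepsilon$ from the critical level $h_*$. We prove that, on both sides of $h_*$, non-critical behavior sets in at a scale at most $\exp\{c\log^2(1/\varepsilon)\}$. As an application, we determine the exponential cost of disconnecting a large box with an explicit error term, uniformly across the phase transition. Whether the correlation length is bounded by a power of $1/\varepsilon$ remains open.

## 0 Introduction

The excursion sets of the Gaussian free field are a basic example of percolation with slowly decaying correlations, see [BLM], [RS]. In [S], Sznitman bounded from above and below the probability that they fail to connect a large box to the boundary of a larger one. His two bounds involve different critical levels, one marking the rapid decay of connections and the other local uniqueness. Duminil-Copin, Goswami, Rodriguez and Severo [DGRS] proved that both coincide with the percolation threshold. The two phases are now understood in much detail, see for instance [N], [CN], [GRS].

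These results concern a fixed non-critical level. They do not say how large a box must be before it looks subcritical or supercritical, and to our knowledge no upper bound on this scale has been available. The aim of this article is to give one.

We now state the results. Let $d\ge3$, and let $\varphi$ be the centered Gaussian field on $\mathbb Z^d$ whose covariance is the Green function $g$ of simple random walk. Let $h_*$ be the supremum of the levels $\alpha$ at which $\{\varphi\ge\alpha\}$ percolates. We write $B_N$ and $S_N$ for the ball and the sphere of radius $N$ in the sup-norm, and $\overset{\alpha}{\leftrightarrow}$ for connection by a nearest neighbor path in $\{\varphi\ge\alpha\}$. For $\beta\le\alpha$ we introduce the existence and local uniqueness events

$$\mathsf{Ex}_N(\alpha)=\{B_N\overset{\alpha}{\leftrightarrow}S_{10N}\},\tag{0.1}$$

$$\mathsf{Un}_N(\alpha,\beta)=\left\{\begin{array}{l}\text{any two paths in }\{\varphi\ge\alpha\}\text{ from }B_{4N}\text{ to }S_{8N}\\ \text{are connected in }\{\varphi\ge\beta\}\cap B_{10N}\end{array}\right\}.\tag{0.2}$$

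Our main result is Theorem 6.1. It states that, with $\varepsilon_N=e^{-c\sqrt{\log N}}$ and $N$ large,

$$\mathbb P[0\overset{\alpha}{\leftrightarrow}S_N]\le e^{-N^{1/10}},\quad\text{for all }\alpha\ge h_*+\varepsilon_N,\tag{0.3}$$

$$\mathbb P[\mathsf{Ex}_N(\alpha)\cap\mathsf{Un}_N(\alpha,\alpha-\varepsilon_N)]\ge1-e^{-N^{1/10}},\quad\text{for all }\alpha\le h_*-\varepsilon_N.\tag{0.4}$$

Define the correlation length $\xi(\alpha)$ as the scale from which the estimate in (0.3) holds, if $\alpha>h_*$, and from which the estimate in (0.4) holds with $\mathsf{Un}_N(\alpha,\alpha-|h_*-\alpha|)$, if $\alpha<h_*$. Then

$$\xi(\alpha)\le\exp\Big\{c\log^2\frac1{|\alpha-h_*|}\Big\},\quad\text{for }0<|\alpha-h_*|\le\tfrac12 .\tag{0.5}$$

For comparison, the best published bound known to us for Bernoulli percolation in general dimension is $\exp\{c|p-p_c|^{-2}\}$, due to Duminil-Copin, Kozma and Tassion [DKT]. We do not use the main theorem of [DGRS], which is recovered along the way.

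As an application, fix $M>1$ and let $A_N$ be the disconnection event of [S]: there is no path in $\{\varphi\ge\alpha\}$ from the outer boundary $\partial B_N$ to $S_{[MN]}$. We show in Theorem 7.1 that for large $N$, uniformly over $\alpha$ in a bounded set,

$$\Big|\frac1{N^{d-2}}\log\mathbb P[A_N]+\frac1{2d}(h_*-\alpha)_+^2\,\mathrm{cap}_{\mathbb R^d}([-1,1]^d)\Big|\le e^{-c\sqrt{\log N}},\tag{0.6}$$

where $\mathrm{cap}_{\mathbb R^d}$ is the Brownian capacity. In particular, the rate $(h_*-\alpha)^2$ remains exact when $\alpha$ tends to $h_*$ from below like any negative power of $\log N$.

One expects $\xi$ to diverge like a power, with exponent $2/(d-2)$ when $d<6$, see [WH], and [DPR] for the metric graph. We do not reach a power law, and we do not decide whether percolation occurs at $h_*$.

Let us outline the proof. At the price of changing the level by a negative power of $\ell$, we replace $\varphi$ by a field with range of dependence $\ell$, and work at scales up to $R=e^{c\log^2\ell}$. We may then lose powers of $\ell$, but never powers of $R$.

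The first step is to carry out local modifications, as in [AG], at a cost polynomial in $\ell$. We obtain them from the Gaussian covariance formula, see [BMR] for a related use of that formula.

The second step shows that, after a small sprinkling, any two points at distance $r\le R$ are connected within a box of size $cr$ with probability at least $\ell^{-c}$, uniformly in $r$. It combines the OSSS inequality, used as in [DRT] and [H], with a comparison between a cluster and an independent copy, in the spirit of [AN].

In the third step, this bound lets us merge long clusters, by an argument akin to [BT]. Local uniqueness follows as soon as one annulus is blocked with probability less than a fixed negative power of $\ell$.

The last step finds such an annulus. Talagrand's inequality [T], applied once as in [DKT], gains only a logarithm. We apply it inside each block of a hierarchy, conditionally on the outside of the block. If every annulus could be blocked at polynomial cost, the total influence would double at each generation. After $c\log\ell$ generations it would exceed a large power of $\ell$, which is impossible at most levels. We use neither the gluing inequality conjectured in [KN] and recently proved (see [G]), nor the method of [DERST].

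The article is organized as follows. Section 1 collects notation and known facts. Sections 2 to 5 contain the four steps above. In Section 6 we prove (0.3) and (0.4), and in Section 7 we prove (0.6).

Positive constants $c,c'$ depend only on $d$ and may change from line to line. Numbered constants keep their value.

## 1 Notation and some useful facts

In this section we recall the finite range decomposition of the field, a Peierls estimate, and two inequalities on product spaces.

We write $|x|$ for the sup-norm, and $B(x,r)$, $S(x,r)$ for the ball and sphere centered at $x$. A site is *open at level $\alpha$* when the field under consideration is at least $\alpha$ there. All sites of an open path, including its ends, are open. The events (0.1), (0.2) make sense for any field.

We use the decomposition of [DGRS]. Let $Q$ be the transition matrix of the lazy simple random walk. Then $g=\frac12\sum_{n\ge0}Q^n$, and $Q=JJ^T$, where $J(x,e)=(4d)^{-1/2}1\{x\in e\}$ for a site $x$ and an edge $e$. Applying $2^{-1/2}Q^k$ and $2^{-1/2}Q^kJ$ to independent white noises on sites and edges, we obtain independent fields $\psi^n$ with covariances $\frac12Q^n$ and sum $\varphi$. The variables $\psi^0_x$ are i.i.d. with variance $\frac12$.

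Set $\varphi^\ell=\psi^0+\dots+\psi^\ell$ and $\varphi^\infty=\varphi$. For $\ell<\infty$, collect in $Z_z$ the noise variables of $\varphi^\ell$ attached to $z$ and to the edges $\{z,z+e_i\}$. The $Z_z$ are i.i.d., and

$$\varphi^\ell_x\text{ is an increasing function of }(Z_z)_{z\in B(x,\ell)}.\tag{1.1}$$

Hence the FKG inequality holds. The law of $\varphi^\ell$ is invariant under the lattice symmetries. Its covariance $g_\ell$ satisfies $0\le g_\ell\le g$ and $\sum_yg_\ell(x,y)\le\ell$, and vanishes when $|x-y|>\ell$. Since $\varphi_x-\varphi_x^\ell$ has variance at most $c\ell^{-1/2}$,

$$\mathbb P\big[\max_{B_N}|\varphi^m-\varphi^\ell|>\gamma\big]\le cN^d e^{-c'\gamma^2\sqrt\ell},\quad\text{for }\ell\le m\le\infty.\tag{1.2}$$

**Lemma 1.1.** *There is $c_0>0$ such that, for the field $\varphi^\ell$, $L\ge\ell$ and $N\ge L/c_0$:*

*i) if $\mathbb P[B_L\overset\alpha\leftrightarrow S_{2L}]\le c_0$, then $\mathbb P[0\overset\alpha\leftrightarrow S_N]\le e^{-N/L}$;*

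*ii) if $\mathbb P[\mathsf{Ex}_L(\alpha)\cap\mathsf{Un}_L(\alpha,\beta)]\ge1-c_0$, then $\mathbb P[\mathsf{Ex}_N(\beta)\cap\mathsf{Un}_N(\alpha,\beta)]\ge1-cN^de^{-N/L}$.*

*Proof.* Call $x\in L\mathbb Z^d$ bad when the translate by $x$ of the unlikely event occurs. These events are $cL$-dependent. For small $c_0$, a given site therefore starts a $*$-path of $n$ distinct bad sites with probability at most $e^{-100n}$. This gives i).

For ii), we may assume that every $*$-component of bad sites meeting $B_{12N}$ has diameter at most $N/10$. Call a good site free if no such component surrounds it. Exterior $*$-boundaries of $*$-connected sets are connected, see [Ti]. So for $k\le11$, any two free sites in $B_{kN}$ are joined by a path of good sites in $B_{(k+1/2)N}$. Moreover, every path of diameter at least $N/2$ in $B_{11N}$ passes within distance $L$ of a free site.

The paths provided by $\mathsf{Ex}_L(\alpha)$ at neighboring good sites are connected at level $\beta$. Any long path open at level $\alpha$ and passing within distance $L$ of a good site is connected to them. The claim follows. ∎

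Now consider finitely many independent random variables. For a bounded function $F$ of them, let $\mathrm{Inf}_i(F)=\mathbb E|F-F^{(i)}|$, where $F^{(i)}$ is obtained by resampling the $i$-th variable. Suppose that $G\in\{0,1\}$ is computed by an algorithm which reveals the variables one at a time, the $i$-th with probability $\delta_i$. The two-function inequality of [OSSS], whose proof applies to any product space, states that

$$\mathrm{Cov}(F,G)\le\sum_i\delta_i\,\mathrm{Inf}_i(F).\tag{1.3}$$

Given an event $A$ and a set $W$ of variables, let $p_W$ be the conditional probability of $A$ given the variables outside $W$. With $H(p)=-p\log p-(1-p)\log(1-p)$, set

$$v(W)=\mathbb E[p_W(1-p_W)],\qquad \mathfrak h(W)=\mathbb E[H(p_W)].\tag{1.4}$$

The function $v$ is increasing in $W$, and subadditive by the Efron–Stein inequality. The next lemma is a form of Talagrand's inequality due to Keller [K]. We recall the argument.

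**Lemma 1.2.** *If $W_1,\dots,W_m$ partition the variables, then*

$$\mathbb P[A]\,\mathbb P[A^c]\le c\sum_i\frac{\mathfrak h(W_i)}{\log(1/v(W_i))},$$

*and the $i$-th term of the sum is at most $c\,v(W_i)$.*

*Proof.* The last claim follows from Jensen's inequality, since $H(p)\le cu\log(1/u)$ with $u=p(1-p)$.

For the first claim, encode each $W_i$ by a uniform variable on $[0,1]$, and rearrange $A$ monotonically in each coordinate in turn. This preserves $\mathbb P[A]$. By concavity it does not increase any $v(W_i)$ or $\mathfrak h(W_i)$.

For an increasing $A$, flipping the $k$-th binary digit of the $i$-th coordinate changes $1_A$ with probability $I_{i,k}\le c\,\mathbb E[2^{-k}\wedge p_{W_i}(1-p_{W_i})]$. Thus $I_{i,k}\le cv(W_i)$ and $\sum_kI_{i,k}\le c\mathfrak h(W_i)$. We conclude with the inequality $\mathbb P[A]\mathbb P[A^c]\le c\sum I_{i,k}/\log(e/I_{i,k})$ of [T]. ∎

## 2 Local modifications at polynomial cost

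In this section we show that two clusters which come close to each other merge at a rate at least $\ell^{-c}$ when the level decreases.

Throughout Sections 2 to 5, $\ell$ is a large integer, the field is $\chi=\varphi^\ell$, and the integer $R$ and the level $h$ satisfy

$$e^{\log^2\ell}\le R\le e^{\log^3\ell},\qquad\mathbb P[0\overset h\leftrightarrow S_{R^4}]\ge R^{-5d}.\tag{2.1}$$

We write $u\preceq u'$, or $u'\succeq u$, when $u\le\ell^cu'$ with $c$ depending only on $d$. Let $\mathcal C^r_x$ be the open cluster of $x$ in $B(x,r)$, and set $\tau_r^\alpha(x)=\mathbb P[x\in\mathcal C^r_0]$ at level $\alpha$.

By Lemma 1.1 i) and (2.1), $\mathbb P[B_k\overset h\leftrightarrow S_{2k}]\ge c_0$ for $\ell\le k\le R^2$. Hence

$$\mathbb P[0\overset h\leftrightarrow S_k]\ge c(k\vee\ell)^{-d},\quad\text{for }k\le R^2.\tag{2.2}$$

In particular $\tau_1^h(e_1)\succeq1$. As in [C], reflection in a hyperplane and FKG give

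$$\tau_{3r}^\alpha(2x_1e_1)\ge\tau^\alpha_r(x)^2.\tag{2.3}$$

Moving along one axis at a time, we deduce for $\alpha\le h$ and $r'\le r$:

$$\begin{array}{l}\text{if each hyperplane }\{x_1=k\},\ 0\le k\le r',\text{ contains a site with }\tau^\alpha_r(x)\succeq1,\\ \text{then }\tau^\alpha_{5r}(y)\succeq1\text{ for all }y\in B_{r'}.\end{array}\tag{2.4}$$

By (2.2), this applies with $r=r'=3\ell$, so

$$\tau^h_{15\ell}(y)\succeq1,\quad\text{for }y\in B_{3\ell}.\tag{2.5}$$

It will be useful to replace $\chi$ by $\chi+\zeta$, where the *background* $\zeta\ge0$ is deterministic. This only increases connection probabilities. Lemmas 2.1 and 2.2 and formulas (2.6), (2.7) below hold for every background.

Let $F$ depend on the states of finitely many sites, at level $\alpha$ and at finitely many higher levels. Denote by $\nabla_xF$ the jump of $F$ when the field at $x$ crosses $\alpha$ upwards. Denote by $\rho_x$ the conditional density at $\alpha$ of the field at $x$, given all the noise except $\psi^0_x$. With the higher levels held fixed,

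$$-\partial_\alpha\mathbb E[F]=\sum_x\mathbb E[\rho_x\nabla_xF].\tag{2.6}$$

For an event $U$ of this type, let $\lambda_x(U)=\mathbb E[\rho_x;\nabla_x1_U=-1]$. This is the rate at which opening $x$ destroys $U$.

**Lemma 2.1.** *Let $U=U_1\setminus U_2$, where $U_1,U_2$ are increasing events as above and $U_2$ only involves level $\alpha$. Let $E$ be an increasing event of the level-$\alpha$ configuration in a finite set $W$. If $U\cap E=\emptyset$, then*

$$\mathbb P[U]\,\mathbb P[E]\le\ell\sum_{x:\,d(x,W)\le\ell}\lambda_x(U).$$

*Proof.* Let $P_t$ be the Ornstein–Uhlenbeck semigroup of $\chi$. The Gaussian covariance formula gives

$$-\mathbb P[U]\mathbb P[E]=\mathrm{Cov}(1_U,1_E)=\int_0^\infty\sum_{x,y}g_\ell(x,y)\,\mathbb E[\partial_x1_U\;\partial_yP_t1_E]\,dt .$$

Here $1_U$ is a finite combination of indicators of rectangles, and $\partial_x1_U$ is a measure carried by hyperplanes. Its jumps at levels above $\alpha$ are nonnegative, so its negative part has mass $\lambda_x(U)$.

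The derivative $\partial_yP_t1_E$ vanishes for $y\notin W$. Because of the independent component $\psi_y^0$, it lies between $0$ and $e^{-t}(\pi(1-e^{-2t}))^{-1/2}$. The integral of this bound is less than $1$, and $\sum_yg_\ell(x,y)\le\ell$. ∎

Let $\Sigma,\Sigma'$ be subsets of a finite set $D$. A pair $(a,b)$ with $|a-b|\le3\ell$ is a *contact* between $\Sigma$ and $\Sigma'$ if $a$ belongs to $\Sigma$ or is connected to it in $D$, and the same holds for $b$ and $\Sigma'$.

**Lemma 2.2.** *Let $\alpha\le h$, $A=\{\Sigma\overset\alpha\leftrightarrow\Sigma'\text{ in }D\}$ and $U=U_1\setminus A$, with $U_1$ increasing. If $B(a,\ell^2)\subseteq D$, then*

$$\mathbb P[U,\ (a,b)\text{ is a contact}]\preceq\sum_{x\in B(a,\ell^2)}\lambda_x(U).$$

*Proof.* Being a contact is increasing. So an opening that destroys the event on the left makes $A$ occur, and destroys $U$. Apply Lemma 2.1 with $E=\{a\overset\alpha\leftrightarrow b\text{ in }B(a,15\ell)\}$, and use (2.5). ∎

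Suppose that resampling $Z_z$ changes $1_A$. Then, in the configuration where $A$ fails, there is a contact in $B(z,\ell+1)$. Therefore, for $\alpha\le h$,

$$\sum_{z:\,B(z,2\ell^2)\subseteq D}\mathrm{Inf}_z(1_A)\preceq-\partial_\alpha\mathbb P[A].\tag{2.7}$$

We produce contacts by a last exit argument, as in [GM]. Let $\mathcal K=\{a\}\cup\mathcal C_a^r$. The event $\{\mathcal K=C\}$ depends only on the $Z_z$ with $d(z,C)\le\ell+1$. Replace the $Z_z$ with $d(z,\mathcal K)\le\ell+1$ by fresh copies. The resulting field $\chi'$ has the law of $\chi$ and is independent of $\mathcal K$ and of the replaced variables. It agrees with $\chi$ at distance more than $2\ell+1$ from $\mathcal K$. Looking at the last visit of a path to this neighborhood of $\mathcal K$, we see that

$$\begin{array}{l}\text{a }\chi'\text{-open path from }\mathcal K\text{ to }\Sigma'\text{ contains a site }b\text{ such that,}\\ \text{for some }a'\in\mathcal K,\ (a',b)\text{ is a contact between }\{a\}\text{ and }\Sigma'\text{ for }\chi,\end{array}\tag{2.8}$$

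in any domain containing $\mathcal K$ and the path.

**Lemma 2.3.** *Let $\alpha\le h$ and $r\ge\ell^2$. Consider clusters at level $\alpha$, with primes referring to an independent copy of $\chi$. Then*

$$\tau_{2r}^{\alpha-\ell^{-3}}(x)\succeq\mathbb P\Big[x\in\bigcup_{y\in\mathcal C_0^r}\mathcal C'^{\,r}_y\Big].$$

*Proof.* Call $p$ the probability on the right. By (2.8), with probability at least $p$ there is a contact $(a,b)$ between $\{0\}$ and $\{x\}$ in $B_{2r}$, with $a\in B_r$. This persists at all levels $\beta\le\alpha$. Lemma 2.2 gives $p\preceq\tau^\beta_{2r}(x)-\partial_\beta\tau^\beta_{2r}(x)$. Integrate over $\beta\in[\alpha-\ell^{-3},\alpha]$. ∎

## 3 A lower bound on the two-point function

The object of this section is the following proposition. Its point is that the bound does not deteriorate with $r$. Here $\zeta=0$ and $\eta=\ell^{-3}$.

**Proposition 3.1.** *With $c_1=1200$ and $h_1=h-\ell^{-2}$,*

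$$\tau^{h_1}_{c_1r}(x)\succeq1,\quad\text{for }\ell^4\le r\le R\text{ and }x\in B_r.\tag{3.1}$$

We first treat the one-arm probability.

**Lemma 3.2.** *With $m=[R^{3/2}]$, one has $\mathbb P[0\overset{h-\eta}\longleftrightarrow S_m]\succeq1$.*

*Proof.* Let $k=R^2$, and let $\theta_j$ be the probability of $\{0\leftrightarrow S_j\}$. To decide whether $0\leftrightarrow S_k$, pick $j$ uniformly in $\{1,\dots,k\}$ and explore the clusters of $S_j$ in $B_k$. A given $Z_z$ is revealed with probability at most $c\ell^d(m/k+\theta_m)$. By (1.3) and (2.7),

$$\theta_k(1-\theta_k)\preceq(R^{-1/2}+\theta_m)(-\partial_\alpha\theta_k).$$

By (2.2), there is a level in $[h-\eta,h]$ where $-\partial_\alpha\log\theta_k\le c\eta^{-1}\log R\preceq1$. At this level $1\preceq R^{-1/2}+\theta_m$, because $\theta_k\le\theta_m$. The claim follows, since $R$ exceeds any fixed power of $\ell$. ∎

As a consequence, mass can be moved from one hyperplane to any other. For $\alpha\le h-\eta$, $\ell^2\le r\le60R$ and $|k|,|t|\le r$,

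$$\sum_{x_1=k}\tau_{4r}^{\alpha-\eta}(x)\succeq\sum_{x_1=t}\tau^\alpha_r(x).\tag{3.2}$$

Indeed, by Lemma 3.2 and symmetry, $\mathcal C_0^{2r}$ contains a site $y$ with $y_1=k-t$ with probability $\succeq1$. We then apply Lemma 2.3 with $2r$ in place of $r$.

Set $X(\alpha,r)=\sum_x\tau_r^\alpha(x)$, the mean size of $\mathcal C_0^r$.

**Lemma 3.3.** *For $\alpha\le h-\eta$ and $\ell^4\le r\le R$,*

$$X(\alpha-2\eta,60r)\ge\min\{\ell X(\alpha,r),\,\ell^{-c}r^d\}.$$

*Proof.* Write $X=X(\alpha,r)$, and assume that

$$X(\alpha-2\eta,60r)\le\ell X.\tag{3.3}$$

*Step 1.* We show that, at level $\alpha-\eta$,

$$\mathbb P\big[|\mathcal C_0^{4r}|\ge\kappa X\big]\ge\kappa,\quad\text{for some }\kappa\succeq1.\tag{3.4}$$

By (3.3) and averaging, there are $\beta\in[\alpha-\eta,\alpha]$ and $s\in[r,2r]$ with

$$-\partial_\beta X(\beta,s)\preceq X,\qquad X(\beta,s)-X(\beta,s-3\ell^2)\le cX/\ell .$$

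We work at level $\beta$. Let $\mathcal G$ contain each site independently with probability $1-e^{-1/X}$. Set $F=|\mathcal C_0^s|$, $G=1\{\mathcal C^s_0\cap\mathcal G\ne\emptyset\}$ and $\delta=\mathbb P[0\in\mathcal G]+\mathbb P[\mathcal C_0^{4r}\cap\mathcal G\neq\emptyset]$. Since $\mathbb E[F]\ge X$,

$$\mathbb E[FG]=\mathbb E[F(1-e^{-F/X})]\ge\tfrac16\mathbb E[F],\qquad\mathbb E[G]\le\delta.$$

Group the $Z_z$ with $|z|>s-2\ell^2$ into a single variable. Its influence on $F$ is at most $cX/\ell$. Given $\mathcal G$, compute $G$ by revealing this variable and then exploring the clusters of $\mathcal G$ in $B_s$. Averaging over $\mathcal G$, each other $Z_z$ is revealed with probability at most $c\ell^d\delta$.

Now $F$ is a sum of indicators of connection events. So (1.3) and (2.7) give $(\frac16-\delta)\mathbb E[F]\le\ell^c\delta X+cX/\ell$, whence $\delta\succeq1$.

For every $t>0$ one has $\delta\le1/X+t+\mathbb P[|\mathcal C_0^{4r}|\ge tX]$. Taking $t=\delta/4$ gives (3.4) if $X\ge4/\delta$. Otherwise (3.4) follows from $\mathbb P[0\text{ is open}]\succeq1$.

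*Step 2.* We show that, for a suitable $c$,

$$\mathcal T=\{x:\tau_{12r}^{\alpha-\eta}(x)\ge\ell^{-c}\}\quad\text{satisfies}\quad|\mathcal T|\succeq X.\tag{3.5}$$

Work at level $\alpha-\eta$, and let $\mathcal C=\mathcal C_0^{4r}$. In an independent configuration, call a cluster of $B_{8r}$ large if it has at least $\kappa X$ sites. Let $J$ be the number of large clusters meeting $\mathcal C$. By Lemma 2.3, used with $12r$, and by (3.3), we have $\kappa X\,\mathbb E[J]\preceq X$. Hence $\mathbb E[J]\preceq1$.

Let $f$ be the fraction of the sites of $\mathcal C$ that lie in large clusters. Let $f'$ be the fraction of the pairs in $\mathcal C\times\mathcal C$ that lie in a common cluster of the independent configuration. By Cauchy–Schwarz, $f^2\le Jf'$.

On the event $\mathcal E=\{|\mathcal C|\ge\kappa X\}$, (3.4) gives $\mathbb E[f;\mathcal E]\ge\kappa^2$. A second use of Cauchy–Schwarz yields $\mathbb E[f';\mathcal E]\succeq1$. So there are a set $C$ with $|C|\ge\kappa X$ and a site $y\in C$ such that $\sum_{y'\in C}\tau^{\alpha-\eta}_{12r}(y'-y)\succeq|C|$. This proves (3.5).

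*Step 3.* Apply (3.2) with $12r$, sum over $k$, and use (3.3). We find that $|\mathcal T\cap\{x_1=t\}|\preceq X/r$ for every $t$. By (3.5), $\mathcal T$ meets $\succeq r$ of these hyperplanes.

By (2.3), there are thus $\succeq r$ integers $|k|\le12r$ with $\tau^{\alpha-\eta}_{36r}(2ke_1)\succeq1$. Using FKG along the $d$ axes, we obtain $\succeq r^d$ sites with $\tau_{60r}^{\alpha-\eta}(x)\succeq1$. ∎

*Proof of Proposition 3.1.* Let $r_i=60^i\ell^4$ and $\alpha_i=h-(2i+1)\eta$. Clearly $X(\alpha_0,r_0)\succeq r_0^d$. Since $\ell\ge60^d$, Lemma 3.3 and induction give $X(\alpha_i,r_i)\ge\ell^{-c}r_i^d$ whenever $r_i\le60R$, with $c$ independent of $i$.

Choose $i$ with $r\le r_i\le60r$. Some hyperplane carries mass $\succeq r_i^{d-1}$ for $\tau^{\alpha_i}_{r_i}$. By (3.2), every hyperplane $\{x_1=k\}$ with $0\le k\le r_i$ contains a site with $\tau_{4r_i}^{\alpha_i-\eta}(x)\succeq1$. Finally $\alpha_i-\eta\ge h_1$, because $i\le\log^3\ell$. We conclude with (2.4). ∎

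## 4 Local uniqueness from a disconnection estimate

In this section we use (3.1) to merge long clusters. We obtain a bound on a two-arm event, in the tradition of [AKN], and a criterion for local uniqueness. All levels are at most $h_1$.

Given $0<\eta\le1$ and an integer $r\le R/10$, we set

$$\sigma=[\eta r\ell^{-c_2}],\quad\text{and assume that }\sigma\ge\ell^4.\tag{4.1}$$

The constant $c_2$ is fixed in the next lemma. Note that $r/\sigma\preceq1/\eta$.

**Lemma 4.1.** *For large $c_2$ and any background, the following holds with probability at least $1-e^{-\ell/2}$. Every $a\in B_{2R}$ with $a\overset\alpha\leftrightarrow S(a,r)$ is connected to $\sigma\mathbb Z^d$ in $B(a,r)$ at level $\alpha-\eta$.*

*Proof.* Fix $a$. For $\beta<\alpha$, let $U_\beta$ be the event that $a\overset\alpha\leftrightarrow S(a,r)$ and $a$ is not connected to $\sigma\mathbb Z^d$ in $B(a,r)$ at level $\beta$. Explore $\mathcal K=\{a\}\cup\mathcal C_a^r$ at level $\beta$. This determines whether $U_\beta$ occurs.

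On $U_\beta$, the set $\mathcal K$ contains $cr/\sigma$ sites $y$ whose balls $B(y,2c_1\sigma)$ are disjoint and contained in $B(a,r)$. By (3.1), each of them is connected to $\sigma\mathbb Z^d$ within $B(y,c_1\sigma)$ in the field $\chi'$, with conditional probability $\succeq1$.

By (2.8), the expected number of contacts between $\{a\}$ and $\sigma\mathbb Z^d$ on $U_\beta$ is therefore $\succeq(r/\sigma)\mathbb P[U_\beta]$. Lemma 2.2 and (2.6) give

$$\partial_\beta\mathbb P[U_\beta]\succeq(r/\sigma)\,\mathbb P[U_\beta].$$

Hence $\mathbb P[U_{\alpha-\eta}]\le\exp\{-\ell^{-c}\eta r/\sigma\}\le e^{-\ell}$, if $c_2$ is large. Sum over $a$. ∎

Now let $D$ be a box, and let $\mathcal G\subseteq\sigma\mathbb Z^d$ satisfy $B(x,10c_1r)\subseteq D$ for all $x\in\mathcal G$. Suppose that each $x\in\mathcal G$ is *marked* on an increasing event which involves only levels at least $\alpha$, and on which $x$ is open at level $\alpha$.

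For $\beta\le\alpha$, let $\mathcal N_\beta$ be the number of level-$\beta$ clusters of $D$ that contain a marked site. Let $\mathcal P_\beta$ be the number of pairs of marked sites, at distance at most $10r$, that lie in different such clusters.

**Lemma 4.2.** *For any background and $\beta\le\alpha$,*

$$\mathbb E[\mathcal P_{\beta-\eta}]\preceq\eta^{-2d-1}\,\mathbb E[(\mathcal N_\beta-1)_+].$$

*Proof.* For a pair $x,x'$ and a level $\beta'<\alpha$, let $U$ be the event that the pair is counted in $\mathcal P_{\beta'}$. Apply Lemma 2.1 with $E=\{x\leftrightarrow x'\text{ in }B(x,10c_1r)\}$, whose probability is $\succeq1$ by (3.1).

An opening that destroys $U$ lowers $\mathcal N_{\beta'}$. Each site appears in the resulting sums for at most $c(r/\sigma)^{2d}$ pairs. Thus $\mathbb E[\mathcal P_{\beta'}]\preceq\eta^{-2d}\partial_{\beta'}\mathbb E[\mathcal N_{\beta'}]$. Integrate over $[\beta-\eta,\beta]$, using the monotonicity of $\mathcal P_{\beta'}$. ∎

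For $\ell r\le L\le R/3$, we define the two-arm event

$$\Pi(x)=\left\{\begin{array}{l}\text{two paths from }B(x,3r)\text{ to }S(x,L)\text{ are open at level }\alpha\\ \text{and are not connected in }B(x,10L)\text{ at level }\alpha-2\eta\end{array}\right\}.\tag{4.2}$$

**Lemma 4.3.** *Let the background be random and independent of $\chi$, with a law invariant under $r\mathbb Z^d$. Then, for $x\in B_R$,*

$$\mathbb P[\Pi(x)]\preceq\eta^{-3d-1}\,r/L.$$

*Proof.* Take $D=B(x,3L)$ and $\mathcal G=\sigma\mathbb Z^d\cap B(x,2L+r)$. Mark a site when its cluster in $D$ at level $\alpha-\eta$ contains at least $L/4r$ sites of $\mathcal G$. Then $\mathcal N_{\alpha-\eta}\le4r|\mathcal G|/L$.

Let $x'\in(x+r\mathbb Z^d)\cap B(x,L)$. On the event of Lemma 4.1, an open path from $B(x',3r)$ to $S(x',L)$ is connected at level $\alpha-\eta$ to at least $L/4r$ sites of $\mathcal G$, one of which lies in $B(x',4r)$. So $\Pi(x')$ produces a pair counted in $\mathcal P_{\alpha-2\eta}$. Each pair arises from at most $c$ sites $x'$.

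The events $\Pi(x')$ all have the same probability. Lemma 4.2 therefore gives

$$(L/r)^d\big(\mathbb P[\Pi(x)]-e^{-\ell/2}\big)\preceq\eta^{-2d-1}(L/\sigma)^d\,r/L,$$

and the claim follows. ∎

We come to the criterion for local uniqueness. Here $\zeta=0$.

**Proposition 4.4.** *There is an integer $c_3$ with the following property, where $\Gamma=\ell^{c_3}$. Suppose that $\alpha\le h_1$, $\Gamma\le r\le R/\Gamma^2$ and*

$$\mathbb P[B_r\overset\alpha\leftrightarrow S_{\Gamma r}]\ge1-\Gamma^{-3d}.\tag{4.3}$$

*Then, for $L=[\Gamma r/20]$,*

$$\mathbb P[\mathsf{Ex}_L(\alpha)\cap\mathsf{Un}_L(\alpha,\alpha-\ell^{-2})]\ge1-1/\ell.$$

*Proof.* Take $\eta=\ell^{-3}$ and $D=B_{10L}$. For $0\le i\le2d+4$, set $t_i=7L-iL/(d+2)$ and $\mathcal G_i=\sigma\mathbb Z^d\cap B_{t_i}$.

Mark $x$ when it is connected in $B(x,2r)$, at level $\alpha-\eta$, to a site which is connected to $S_{8L}$ in $B_{8L}$ at level $\alpha$. Write $\mathcal N^i,\mathcal P^i$ for the quantities attached to $\mathcal G_i$.

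Let $\mathcal H$ be the event that the conclusion of Lemma 4.1 holds and that $B(y,r)\overset\alpha\leftrightarrow S(y,\Gamma r)$ for all $y\in r\mathbb Z^d\cap B_{7L}$. Then $\mathbb P[\mathcal H^c]\le c\Gamma^{-2d}$. On $\mathcal H$, the event $\mathsf{Ex}_L(\alpha)$ occurs, and each such $y$ has a marked site within distance $2r$. We claim that

$$\mathcal P^i_\beta\ge c\Gamma\,(\mathcal N_\beta^{i+1}-1)_+\quad\text{on }\mathcal H,\text{ for }\beta\le\alpha-\eta.\tag{4.4}$$

Suppose that $\mathcal N^{i+1}_\beta\ge2$, and let $k\in[t_{i+1}+2r,t_i-2r]$ be a multiple of $10r$. Each cluster counted in $\mathcal N_\beta^{i+1}$ contains a path, open at level $\alpha$, which crosses $S_k$. So it has a marked site within distance $2r$ of a point of $r\mathbb Z^d\cap S_k$.

The set $r\mathbb Z^d\cap S_k$ is connected in $r\mathbb Z^d$, and each of its points has a marked site within distance $2r$. Hence, for each of these clusters, there are two marked sites within distance $2r$ of $S_k$ and within distance $5r$ of each other, exactly one of which lies in the cluster. A pair serves for one $k$ and at most two clusters. This proves (4.4).

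Let $u_i=\mathbb E[(\mathcal N^i_{\alpha-(i+1)\eta}-1)_+]$. By Lemma 4.2 and (4.4),

$$u_{i+1}\le\ell^c\Gamma^{-1}u_i+|\mathcal G_0|\,\mathbb P[\mathcal H^c],\qquad u_0\le|\mathcal G_0|\le\ell^c\Gamma^d,$$

with $c$ independent of $c_3$. For large $c_3$, this gives $u_{i+1}\le\Gamma^{-1/2}u_i+\Gamma^{-1}$ and $u_0\le\Gamma^{d+1}$. Therefore $u_{2d+4}\le3/\Gamma$.

Thus, with probability at least $1-1/\ell$, the event $\mathcal H$ occurs and all marked sites of $B_{5L}$ are connected in $D$ at level $\alpha-\ell^{-2}$. On $\mathcal H$, every path from $B_{4L}$ to $S_{8L}$ that is open at level $\alpha$ is connected to one of these sites. ∎

## 5 A multi-scale sharp threshold estimate

In this section we show that (4.3) holds at some scale. This is the only place where $R$ must be as large as $e^{c\log^2\ell}$ with a large constant.

**Theorem 5.1.** *There is $c_4\ge1$ with the following property. If (2.1) holds and $R\ge e^{c_4\log^2\ell}$, then for some $L\in[\ell,R]$ and all $\alpha\le h-3\ell^{-2}$,*

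$$\mathbb P[\mathsf{Ex}_L(\alpha)\cap\mathsf{Un}_L(\alpha,\alpha-\ell^{-2})]\ge1-1/\ell .$$

*Proof.* By Proposition 4.4 and monotonicity, it suffices to rule out the possibility that, at level $h-3\ell^{-2}$,

$$\mathbb P[B_r\not\leftrightarrow S_{\Gamma r}]\ge q:=\Gamma^{-3d},\quad\text{for all }\Gamma\le r\le R/\Gamma^2.\tag{5.1}$$

We assume (5.1) and derive a contradiction.

*Step 1: a random background.* We will choose a large integer $m_1$, and then a much larger even integer $m_2$. The constants $c$ below, including those hidden in $\preceq$, depend on neither. Set

$$\eta=\ell^{-m_1},\qquad K=\ell^{m_2},\qquad r_j=K^{j+1},\qquad n=\lceil\log_2(1/\eta)\rceil.$$

We take $c_4$ so large that $\Gamma^3r_{n+4}\le R$.

Let $Y_{j,y}$, for $0\le j\le n$ and $y\in r_j\mathbb Z^d$, be independent standard exponential variables, independent of $\chi$. We say that $Y_{j,y}$ is of generation $j$ and located at $y$. Define

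$$\zeta_x=\eta\sum_{j=0}^n\sum_{y\in r_j\mathbb Z^d}(Y_{j,y}\wedge\ell)\prod_{i=1}^d\Big(1-\frac{|x_i-y_i|}{r_j}\Big)_+ .\tag{5.2}$$

For each $j$, the products form a partition of unity. In particular $0\le\zeta\le\ell^{-2}$.

From now on, "open" refers to $\chi+\zeta$, at a level $\alpha\in[h_1-\ell^{-2},h_1]$. The background lets us sprinkle locally without leaving the model, because

$$\text{adding }s\text{ to }k\text{ of the }Y_{j,y}\text{ multiplies the probability of any event by at most }e^{ks}.\tag{5.3}$$

*Step 2: the event.* For $0\le i\le K$, let

$$A_i=\{B_{s_i}\overset\alpha\leftrightarrow S_{t_i}\},\qquad s_i=r_{n+3}+ir_{n+2},\qquad t_i=3\Gamma r_{n+3}-ir_{n+2}.$$

These events increase with $i$. Lemma 3.2 and (5.1) give $\mathbb P[A_i]\,\mathbb P[A_i^c]\succeq1$. By averaging, we can fix $i<K$ and $\alpha$ such that

$$I:=-\partial_\alpha\mathbb P[A_i]\le3\ell^2,\qquad\mathbb P[A_{i+1}\setminus A_i]\le3/K.\tag{5.4}$$

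Write $A=A_i$, $s=s_i$ and $t=t_i$. The quantities $p_W,v,\mathfrak h$ of (1.4) refer to $A$ and to the variables $Z_z,Y_{j,y}$. We have

$$\sum_zv(Z_z)\preceq I,\qquad\sum_yv(Y_{j,y})\le\eta I\quad\text{for each }j.\tag{5.5}$$

The first bound is (2.7). For the second, note that given the other variables, $A$ is a threshold event for $Y_{j,y}$. Since $Y_{j,y}$ is exponential, $p(1-p)$ is at most the derivative of the conditional probability of $A$ under a shift of $Y_{j,y}$. These derivatives are bounded by means of (2.6), and their sum is at most $\eta I$ by (5.2).

Let the *block* $W_j(x)$ consist of the $Z_z$, and of the variables of generation less than $j$, that are located in $x+[0,r_j)^d$. It only affects sites of $B(x,2r_j)$. Define

$$V_j=r_j^{-d}\sum_{s+r_{j+1}\le|x|\le t-r_{j+1}}v(W_j(x)).$$

By subadditivity and (5.5), $V_0\preceq1$. Moreover,

$$\mathbb P[A]\,\mathbb P[A^c]\le V_n+\eta I+3/K.\tag{5.6}$$

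To see this, tile $\mathbb Z^d$ by cubes of side $r_n$. Split the variables into the blocks that appear in $V_n$, the variables of generation $n$, and a remainder $W$. The remainder does not affect the sites with $s_{i+1}\le|x|\le t_{i+1}$. So $p_W>0$ implies $A_{i+1}$, and $v(W)\le\mathbb P[A_{i+1}\setminus A]$. Use subadditivity and average over the translates of the tiling.

We will prove that

$$V_j\le\tfrac12V_{j-1}+c\eta\ell^2,\quad\text{for }1\le j\le n.\tag{5.7}$$

Given (5.7), we have $V_n\preceq\eta$, and (5.6) yields $1\preceq\eta$. This is the desired contradiction when $m_1$ is large.

*Step 3: entropy is comparable to variance.* Let $j<n$, $r=r_j$, and $s+2r_{j+1}\le|x|\le t-2r_{j+1}$. Put $p=p_{W_j(x)}$. Let $W^+$ consist of the $Z_z$, and of the variables of generation at most $j$, that are located in $B(x,4\Gamma r)$. Put $p^+=p_{W^+}$. We claim that

$$\mathbb P[0<p<1]\le\ell^c\eta^{-2d}\,v(W^+)+ce^{-\ell/2}.\tag{5.8}$$

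In the next two paragraphs we condition on the variables outside $W^+$.

Let $w$ be the conditional probability that $\frac12\le p<1$. Then $p^+\ge w/2$. If $p<1$, the decreasing event "$A$ fails when all of $B(x,2r)$ is closed" occurs. Intersect it with the event that $B(x,2r)\not\leftrightarrow S(x,2\Gamma r)$ for $\chi$ at level $h-3\ell^{-2}$. On the intersection, $A$ fails. By FKG and (5.1), $1-p^+\ge qw$. Hence $p^+(1-p^+)\ge qw/4$.

Next let $w$ be the conditional probability that $0<p<\frac12$, that the conclusion of Lemma 4.1 holds for $r$, $\eta$ and the background $\zeta$, and that all $Y_{j,y}$ with $y\in B(x,6r)$ are at most $\ell-1$. Then $1-p^+\ge w/2$. On this event, both $B_s$ and $S_t$ are connected to $B(x,2r+1)$. Add $1$ to these $Y_{j,y}$, which raises $\zeta$ by $\eta$ on $B(x,5r)$. Then $B_s$ and $S_t$ become connected to sites $y$ and $y'$ of $\sigma\mathbb Z^d\cap B(x,4r)$. By (5.3), some pair $y,y'$ satisfies $y\leftrightarrow B_s$ and $y'\leftrightarrow S_t$ in the unmodified model with conditional probability $\succeq\eta^{2d}w$. By FKG and (3.1), $p^+\succeq\eta^{2d}w$. Hence $p^+(1-p^+)\succeq\eta^{2d}w$.

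Taking expectations proves (5.8).

For $0<u\le\frac14$, one has $H(p)\le c\log(1/u)\,p(1-p)+cu1\{0<p<1\}$. Choose $u=\Gamma^{-d}\ell^{-c}\eta^{2d}$, with $c$ as in (5.8). This gives

$$\mathfrak h(W_j(x))\le cm_1\log\ell\;v(W_j(x))+c\Gamma^{-d}v(W^+)+ce^{-\ell/2}.$$

The set $W^+$ is covered by $c\Gamma^d$ blocks $W_j(x')$, which are at fixed displacements from $x$, together with variables of generation $j$. Summing over $x$ and using (5.5), we obtain

$$r_j^{-d}\sum_{s+2r_{j+1}\le|x|\le t-2r_{j+1}}\mathfrak h(W_j(x))\le cm_1\log\ell\;V_j+c\eta\ell^2.\tag{5.9}$$

*Step 4: the inner sub-blocks have small influence.* Let $1\le j\le n$, and let $x$ appear in the sum defining $V_j$. Put $r=r_{j-1}$ and $L=\sqrt K\,r$. Let $\mathcal Y$ be the set of variables of generation $j$ located in $B(x,3r_j)$, and let $\widehat W=W_j(x)\cup\mathcal Y$.

The set $\widehat W$ is made of $K^d$ sub-blocks $W_{j-1}(x')$ and of single variables of generations $j-1$ and $j$. Call a sub-block *inner* if $B(x',20L)\subseteq x+[0,r_j)^d$. We claim that for an inner sub-block, with $p=p_{W_{j-1}(x')}$,

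$$\mathbb E\big[p(1-p)\,\big|\,\text{the variables outside }\widehat W\big]\le K^{-1/(30d)}.\tag{5.10}$$

We work under this conditional law. Since $p(1-p)\le(1-p)1\{p>0\}$, the left-hand side is at most the probability that $A$ fails while both $B_s$ and $S_t$ are connected to $B(x',3r)$.

Add $\delta=K^{-1/(20d)}$ to the variables of $\mathcal Y$. By (5.3), this turns a failure of $A$ into a success with probability at most $c\delta$. Except with probability $ce^{-\ell}$, it raises $\zeta$ by $\delta\eta$ on $B(x',10L)$. In the remaining case, two open paths from $B(x',3r)$ to $S(x',L)$ are not connected in $B(x',10L)$ at level $\alpha-\delta\eta$.

Write $\zeta=\zeta'+\zeta''$, where $\zeta'$ collects the generations less than $j$. On $B(x',10L)$, the oscillation of $\zeta''$ is at most $c\eta\ell L/r_j\le\delta\eta/2$. So the event $\Pi(x')$ occurs for the background $\zeta'$, with $\delta\eta/4$ in place of $\eta$, and with $\alpha-\max_{B(x',10L)}\zeta''$ in place of $\alpha$.

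Given $\zeta''$, this event depends only on $W_j(x)$. The law of $\zeta'$ is invariant under $r\mathbb Z^d$. By Lemma 4.3, the event has probability $\preceq(\delta\eta)^{-3d-1}K^{-1/2}$, which is at most $K^{-1/4}$ when $m_2$ is large compared with $m_1$. This proves (5.10). Note that (4.1) holds in Steps 3 and 4 for such $m_2$, because $r\ge K$.

*Step 5: proof of (5.7).* Apply Lemma 1.2 conditionally on the variables outside $\widehat W$. Use (5.10) for the inner sub-blocks, and the last claim of the lemma for all other terms. Taking expectations,

$$v(W_j(x))\le\frac c{\log K}\sum_{x'\text{ inner}}\mathfrak h(W_{j-1}(x'))+c\sum_{x'\text{ not inner}}v(W_{j-1}(x'))+c\sum_Yv(Y),$$

where $Y$ runs over the single variables of $\widehat W$.

Now sum over $x$ and divide by $r_j^d$. A given sub-block occurs for at most $K^d$ values of $x$, and fails to be inner for at most $cK^{d-1/2}$ of them. A given $Y$ occurs for at most $cr_j^d$ values. By (5.9) and (5.5),

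$$V_j\le c\Big(\frac{m_1}{m_2}+K^{-1/2}\Big)V_{j-1}+c\eta\ell^2 .$$

For $m_2$ large compared with $m_1$, this is (5.7). The proof of Theorem 5.1 is complete. ∎

**Remark 5.2.** The gain in (5.7) comes from comparing $\log K$ with the logarithm of the cost $\ell^{cm_1}$ of connecting or cutting inside a block. This cost must not grow with the size of the block, which is why Proposition 3.1 is needed. A power law in (0.5) would follow along these lines if one generation gained a power of $K$, rather than a factor $2$. ∎

## 6 The width of the critical window

We now return to the Gaussian free field and prove our main result.

**Theorem 6.1.** *There is $c_5>0$ such that, with $\varepsilon_N=e^{-c_5\sqrt{\log N}}$, the bounds (0.3) and (0.4) hold for all $N\ge c$. In particular, (0.5) holds.*

*Proof.* Define the finite-size critical level $h(N_0)$ by

$$\mathbb P\big[0\overset{h(N_0)}\longleftrightarrow S_{N_0}\big]=N_0^{-d}.$$

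This makes sense because the probability is continuous and strictly decreasing in the level. For large $N_0$, set

$$R=[N_0^{1/4}],\qquad\ell=\big[e^{\sqrt{(\log R)/c_4}}\big],\qquad\gamma=\ell^{-1/5}.$$

We first prove that, for $N_0^2\le N\le N_0^5$,

$$\mathbb P[0\overset\alpha\leftrightarrow S_N]\le e^{-N_0^{1/4}},\quad\text{if }\alpha\ge h(N_0)+2\gamma,\tag{6.1}$$

$$\mathbb P[\mathsf{Ex}_N(\alpha)\cap\mathsf{Un}_N(\alpha,\alpha-5\gamma)]\ge1-e^{-N_0^{1/4}},\quad\text{if }\alpha\le h(N_0)-8\gamma.\tag{6.2}$$

At level $h(N_0)$, a union bound gives $\mathbb P[B_{N_0}\leftrightarrow S_{2N_0}]\le c/N_0$. By (1.2), Lemma 1.1 i) applies to $\varphi^{N_0}$ at level $h(N_0)+\gamma$. A second use of (1.2) gives (6.1).

For (6.2), say that a field has property $(L,h,\delta)$ with error $p$ if

$$\mathbb P[\mathsf{Ex}_L(\alpha)\cap\mathsf{Un}_L(\alpha,\alpha-\delta)]\ge1-p\quad\text{for all }\alpha\le h.$$

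Lemma 1.1 ii) turns $(L,h,\delta)$ into $(N,h-\delta,\delta)$. A perturbation of the field by at most $\gamma$ on $B_{10L}$ turns $(L,h,\delta)$ into $(L,h-\gamma,\delta+2\gamma)$, and doubles the error.

By (1.2), the field $\varphi^\ell$ satisfies (2.1) with $h=h(N_0)-\gamma$. By Theorem 5.1, it has property $(L,h(N_0)-2\gamma,\gamma)$ with error $1/\ell$, for some $L\in[\ell,R]$. We then perform four operations:

- We pass to scale $N_0$ with Lemma 1.1 ii).
- We replace $\varphi^\ell$ by $\varphi^{N_0}$. By (1.2), the error is still less than $c_0$.
- We pass to scale $N$ with Lemma 1.1 ii).
- We replace $\varphi^{N_0}$ by $\varphi$.

We end with property $(N,h(N_0)-8\gamma,5\gamma)$ and error at most $cN^d(e^{-N_0}+e^{-c'\gamma^2\sqrt{N_0}})$. This proves (6.2).

It remains to locate $h(N_0)$. Since $\mathbb P[\mathsf{Ex}_N(\alpha)]\le cN^{d-1}\mathbb P[0\overset\alpha\leftrightarrow S_N]$, the bounds (6.1) and (6.2) imply

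$$|h(N)-h(N_0)|\le8\gamma\le e^{-c\sqrt{\log N_0}},\quad\text{for }N_0^2\le N\le N_0^5.$$

Applying this along $N_0,N_0^2,N_0^4,\dots$, we see that $h(N)$ converges to a limit $h_\infty$, and that

$$|h(N_0)-h_\infty|\le2e^{-c\sqrt{\log N_0}}.\tag{6.3}$$

Choosing $N_0=[\sqrt N]$ in (6.1) and (6.2), we obtain (0.3) and (0.4) with $h_\infty$ in place of $h_*$.

In particular, there is no percolation above $h_\infty$. If $\alpha<\alpha'<h_\infty$, the Borel–Cantelli lemma shows that almost surely $\mathsf{Ex}_N(\alpha')$ and $\mathsf{Un}_N(\alpha',\alpha)$ occur for all large $N=2^k$. The paths provided by $\mathsf{Ex}_N(\alpha')$ and $\mathsf{Ex}_{2N}(\alpha')$ both cross from $B_{4N}$ to $S_{8N}$, so they are connected at level $\alpha$. Hence $\{\varphi\ge\alpha\}$ percolates, and $h_\infty=h_*$. ∎

## 7 An application to disconnection

In this section we prove (0.6). We follow the strategy of [S], with a change of measure for the lower bound and columns of boxes for the upper bound. The stretched exponential estimate (0.4) lets us select a single site in each column, which simplifies the Gaussian part of the argument.

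We write $\mathrm{cap}$ for the capacity of simple random walk. We will use the estimate

$$\mathrm{cap}(B_N)=\frac{N^{d-2}}d\,\mathrm{cap}_{\mathbb R^d}([-1,1]^d)\,\big(1+O(N^{-1/(d+1)})\big).\tag{7.1}$$

Indeed, both capacities are reciprocals of minimal energies. Convolving a minimizer with the uniform law on a cube of side $N^{d/(d+1)}$ does not increase its energy. The smoothed measure can be transferred between $\mathbb Z^d$ and $\mathbb R^d$ with the stated relative error. This uses the fact that $g(0,x)$ equals $d$ times the Brownian Green function up to $O(|x|^{-d})$, see [LL].

**Theorem 7.1.** *There is $c>0$ such that, for every $M>1$ and $\alpha_0>0$, the bound (0.6) holds for all large $N$, simultaneously for all $|\alpha|\le\alpha_0$.*

*Proof. Lower bound.* Let $n=[\sqrt N]$ and $a=(h_*+\varepsilon_n-\alpha)_+$. Let $f(x)$ be $a$ times the probability that the walk from $x$ hits $B_{N+2n}$. By (0.3) at scale $n$ and a union bound, $A_N$ has probability at least $\frac12$ for the field $\varphi-f$.

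If $a=0$, we are done. Otherwise the law of $\varphi-f$ has density $e^{G-s^2/2}$ with respect to that of $\varphi$, where $G$ is a centered Gaussian variable with variance $s^2=a^2\,\mathrm{cap}(B_{N+2n})$. By the Neyman–Pearson lemma,

$$\mathbb P[A_N]\ge\mathbb P[G\ge s^2]\ge\frac c{1+s}\,e^{-s^2/2}.$$

The lower bound follows from (7.1).

*Upper bound.* Set $\gamma=1/(100d)$, $\gamma'=\gamma/(2d)$, $L=[N^{(1+\gamma)/(d-1)}]$ and $\varepsilon=\varepsilon_L$. Put $a=h_*-5\varepsilon-\alpha$. We may assume that $a>0$, since otherwise $\mathbb P[A_N]\le1$ suffices.

Call $x\in L\mathbb Z^d$ good if the translate by $x$ of $\mathsf{Ex}_L(h_*-2\varepsilon)\cap\mathsf{Un}_L(h_*-2\varepsilon,h_*-5\varepsilon)$ occurs for the field $\varphi^L$. By (0.4) and (1.2), a site is bad with probability at most $3e^{-L^{1/10}}$. These events are $22L$-dependent.

Let $N'$ be the largest multiple of $L$ not exceeding $N-L$. To each $y\in L\mathbb Z^d\cap S_{N'}$ we attach the column $\{y+kLe:0\le k\le MN/L\}$, where $e$ is the outward normal of a face containing $y$. The number $J$ of columns is of order $N^{d-2-\gamma}$. A column is good if all its sites are good.

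If more than $N^{-\gamma}J$ columns are bad, then $cN^{-\gamma}J$ sites at mutual distances larger than $22L$ are bad. Since $L^{1/10}\ge N^{4\gamma}$, a union bound shows that this has probability at most $e^{-N^{d-2+\gamma}}$.

Within distance $10L$ of a good column, there is a path in $\{\varphi^L\ge h_*-5\varepsilon\}$ from $\partial B_N$ to $S_{[MN]}$. On $A_N$, this path contains a site $x(y)$ with

$$\bar\varphi_{x(y)}\le-a,\quad\text{where }\bar\varphi=\varphi-\varphi^L.$$

The projection onto the cube $[-N',N']^d$ contracts Euclidean distances. Hence

$$|x(y)-x(y')|_2\ge|y-y'|_2-cL.\tag{7.2}$$

We now choose weights. Let $N''=N'-[N^{1-\gamma'}]$. Start the walk from the normalized equilibrium measure of $B_{N''}$, and let $\nu$ be the law of its first visit to $S_{N'}$. Since $g$ is superharmonic,

$$\sum_{z,z'}\nu(z)\nu(z')g(z,z')\le1/\mathrm{cap}(B_{N''}).$$

Comparison with the Poisson kernel of a half-space, see [LL], gives $\nu(z)\le cN^{1-d+\gamma/2}$. Move the mass of each $z$ to a nearest point of $L\mathbb Z^d\cap S_{N'}$, and call the result $\mu$. Then $\mu(y)\le cN^{\gamma/2}/J$.

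Thus on $A_N$, outside the exceptional event above,

$$\sum_{y\text{ good}}\mu(y)\,\bar\varphi_{x(y)}\le-a\,(1-cN^{-\gamma/2}).\tag{7.3}$$

There are at most $\exp\{cN^{d-2-\gamma}\log N\}$ choices for the set of good columns and the sites $x(y)$. For a fixed choice, the sum in (7.3) is a centered Gaussian variable. The covariance of $\bar\varphi$ is bounded by $g$ and by $cL^{-1/2}$.

By (7.2), the pairs with $|y-y'|\ge LN^{\gamma'}$ contribute at most $(1+cN^{-\gamma'})/\mathrm{cap}(B_{N''})$ to its variance. The other pairs contribute at most

$$cN^{\gamma/2}J^{-1}N^{\gamma'(d-1)}L^{-1/2}\le N^{2-d-\gamma}.$$

The Gaussian tail bound now gives

$$\mathbb P[A_N]\le e^{-N^{d-2+\gamma}}+\exp\Big\{cN^{d-2-\gamma}\log N-\tfrac12a^2(1-cN^{-\gamma'})\,\mathrm{cap}(B_{N''})\Big\}.$$

Since $\varepsilon\le e^{-c\sqrt{\log N}}$, the upper bound follows from (7.1). ∎

**Remark 7.2.** At the critical level, Theorem 7.1 gives $\log\mathbb P[A_N]\ge-N^{d-2}e^{-c\sqrt{\log N}}$. One expects a much larger probability there. Our method always spends some sprinkling, and so gives no information on whether $\{\varphi\ge h_*\}$ percolates. ∎

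## References

[AG] M. Aizenman, G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63 (1991).

[AKN] M. Aizenman, H. Kesten, C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111 (1987).

[AN] M. Aizenman, C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

[BLM] J. Bricmont, J. L. Lebowitz, C. Maes. Percolation in strongly correlated systems: the massless Gaussian field. *J. Stat. Phys.* 48 (1987).

[BMR] D. Beliaev, S. Muirhead, A. Rivera. A covariance formula for topological events of smooth Gaussian fields. *Ann. Probab.* 48 (2020).

[BT] I. Benjamini, V. Tassion. Homogenization via sprinkling. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017).

[C] R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. *Ann. Probab.* 43 (2015).

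[CN] A. Chiarini, M. Nitzschner. Entropic repulsion for the Gaussian free field conditioned on disconnection by level-sets. *Probab. Theory Related Fields* 177 (2020).

[DERST] S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov, V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

[DGRS] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. *Duke Math. J.* 172 (2023).

[DKT] H. Duminil-Copin, G. Kozma, V. Tassion. Upper bounds on the percolation correlation length. In *In and Out of Equilibrium 3*, Birkhäuser (2021).

[DPR] A. Drewitz, A. Prévost, P.-F. Rodriguez. Critical exponents for a percolation model on transient graphs. *Invent. Math.* 232 (2023).

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019).

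[G] J.-B. Gouéré. On the proof of the Kozma–Nitzan conjecture. arXiv:2610.30063.

[GM] G. Grimmett, J. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).

[GRS] S. Goswami, P.-F. Rodriguez, F. Severo. On the radius of Gaussian free field excursion clusters. *Ann. Probab.* 50 (2022).

[H] T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. *Probab. Math. Phys.* 1 (2020).

[K] N. Keller. On the influences of variables on Boolean functions in product spaces. *Combin. Probab. Comput.* 20 (2011).

[KN] G. Kozma, S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[LL] G. F. Lawler, V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press (2010).

[N] M. Nitzschner. Disconnection by level sets of the discrete Gaussian free field and entropic repulsion. *Electron. J. Probab.* 23 (2018).

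[OSSS] R. O'Donnell, M. Saks, O. Schramm, R. Servedio. Every decision tree has an influential variable. *Proc. 46th FOCS* (2005).

[RS] P.-F. Rodriguez, A.-S. Sznitman. Phase transition and level-set percolation for the Gaussian free field. *Comm. Math. Phys.* 320 (2013).

[S] A.-S. Sznitman. Disconnection and level-set percolation for the Gaussian free field. *J. Math. Soc. Japan* 67 (2015).

[T] M. Talagrand. On Russo's approximate zero-one law. *Ann. Probab.* 22 (1994).

[Ti] Á. Timár. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* 141 (2013).

[WH] A. Weinrib, B. I. Halperin. Critical phenomena in systems with long-range-correlated quenched disorder. *Phys. Rev. B* 27 (1983).
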